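\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{corC}{Corollary C}
\theoremstyle{definition}
\newtheorem*{question}{Question}
\newcommand{\bC}{\mathbb C}\newcommand{\bP}{\mathbb P}\newcommand{\bZ}{\mathbb Z}
\newcommand{\cO}{\mathcal O}\newcommand{\cA}{\mathcal A}\newcommand{\cF}{\mathcal F}
\newcommand{\cL}{\mathcal L}\newcommand{\cM}{\mathcal M}\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}\newcommand{\cS}{\mathcal S}\newcommand{\cV}{\mathcal V}
\newcommand{\cX}{\mathcal X}
\newcommand{\Db}{\mathrm D^b}\newcommand{\Perf}{\mathrm{Perf}}
\newcommand{\HH}{\mathrm{HH}}\newcommand{\RHom}{\mathrm{RHom}}\newcommand{\Ext}{\mathrm{Ext}}

\begin{document}

\title[Deformations of phantom categories]{Rational blow-downs and deformations of phantom categories}
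\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a phantom category on a rational surface can be deformed to a phantom category on an irrational surface. We construct a phantom on a rational surface containing a $(-4)$-curve, and two smooth and proper families of categories through it. The first consists of phantoms on blow-ups of the plane in ten points. The general members of the second are phantoms on Dolgachev surfaces. The general members of the two families have spaces of first order deformations of dimensions $12$ and $10$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper connects two of the known sources of phantom categories: rational surfaces and Dolgachev surfaces. These surfaces have different Kodaira dimensions, so no smooth family contains both. We prove that they nevertheless carry phantoms which lie in one smooth and proper family of categories.

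\subsection{Phantoms on surfaces}
A \emph{phantom} on a smooth projective variety $Y$ is a non-zero admissible subcategory of $\Db(Y)$ whose Grothendieck group and Hochschild homology vanish. The first examples are due to Gorchinskiy and Orlov \cite{GO} and, on Barlow surfaces, to B\"ohning, Graf von Bothmer, Katzarkov and Sosna \cite{BBKS}. Cho and Lee \cite{CL} found phantoms on Dolgachev surfaces of type $(2,3)$. These are the minimal elliptic surfaces with $p_g=q=0$ and exactly two multiple fibres, of multiplicities $2$ and $3$. Krah \cite{Kr} later found a phantom on the blow-up of $\bP^2$ in ten general points.

A phantom orthogonal to an exceptional collection deforms along with its surface. It may however have other deformations and other limits, and this raises the following problem.

\begin{question}
Can a phantom on a rational surface be deformed to a phantom on an irrational surface?
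\end{question}

We know of no earlier example. Our answer is positive, and it rests on the following geometry.

\subsubsection*{\textbf{Halphen surfaces and rational blow-downs}}
A \emph{Halphen surface of index $3$} is a relatively minimal rational elliptic surface with a triple fibre. It is a blow-up of $\bP^2$ in nine points. Let $X$ be its blow-up at the node of an irreducible nodal fibre. The strict transform of this fibre is a smooth rational curve $C$ with $C^2=-4$. We can move away from $X$ in two ways:
\begin{itemize}
\item we put the ten points in general position, so that $C$ disappears;
\item we contract $C$ and take a $\mathbb Q$-Gorenstein smoothing. This is the rational blow-down of $C$, and it produces a Dolgachev surface.
\end{itemize}

\subsubsection*{\textbf{The main theorem}}
We construct a phantom on $X$ which survives both operations.

\begin{thmA}[Theorems \ref{rational} and \ref{main}]
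There are a surface $X$ as above and a phantom $\cP_X\subset\Db(X)$ with the following properties.
\begin{enumerate}
\item There is a smooth and proper family of categories over an open subset of the space of ten points in $\bP^2$, one of whose fibres is $\cP_X$, such that every fibre is a phantom on the corresponding blow-up.
\item There is a smooth and proper family of categories over a smooth connected pointed curve $(B,0)$ whose fibre at $0$ is equivalent to $\cP_X$, and whose other fibres are phantoms on Dolgachev surfaces of type $(2,3)$.
\end{enumerate}
\end{thmA}

\subsection{Hochschild cohomology}
First order deformations of a smooth and proper category are governed by $\HH^2$. At a general point of either family, they all come from deformations of the surface.

\begin{thmB}[Theorems \ref{rational} and \ref{dolgachev}]
Let $\cP_Y\subset\Db(Y)$ and $\cP_S\subset\Db(S)$ be general members of the families (1) and (2). Then
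$$
\HH^2(\cP_Y)\cong H^1(Y,T_Y)\cong\bC^{12},\qquad \HH^2(\cP_S)\cong H^1(S,T_S)\cong\bC^{10}.
$$
\end{thmB}

Call two categories \emph{deformation equivalent} if they are joined by a chain of smooth and proper families over connected bases. The two theorems have the following immediate consequence.

\begin{corC}
The blow-up of $\bP^2$ in ten general points and a simply connected minimal surface of Kodaira dimension one carry phantoms which are deformation equivalent, but not equivalent. In particular, no deformation invariant of phantoms detects the rationality or the Kodaira dimension of the ambient surface.
\end{corC}

Our phantoms are defined by the exceptional collections constructed below. We do not claim that they coincide with the particular phantoms of \cite{Kr} and \cite{CL}, and we do not know whether those two are deformation equivalent.

\subsection{Relation to work of other authors}
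\begin{itemize}
\item Obtaining Dolgachev surfaces by rational blow-down goes back to Kawamata \cite{Ka1} and Fintushel--Stern \cite{FS}; see also Lee--Park \cite{LP}. Cho and Lee \cite{CL} use such a degeneration, and a computer, to bound the cohomology of line bundles on the general fibre. We need a collection of maximal length that is exceptional on the rational surface itself. All our vanishing statements are checked by hand.
\item The rank two bundle of Section \ref{sec:smoothing} is Hacking's \cite{Ha}. Decompositions for surfaces with cyclic quotient singularities and their smoothings were developed in \cite{KKS, Ka2, TU}. The idea of removing a few objects from a degeneration so that the remainder is smooth and proper is that of categorical absorption \cite{KS1}. Kuznetsov and Shinder \cite{KS2} used it to connect the categories of different families of Fano threefolds. Section \ref{sec:family} is a direct implementation of these ideas in our setting.
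\item The numerical classes in our collection come from applying Krah's involution of the Picard lattice \cite{Kr} to a suitable toric system. Further phantoms on rational surfaces and on Dolgachev surfaces appear in \cite{MXY, HLSZ, KK}. The behaviour of phantoms in smooth families of varieties is studied in \cite{Ma}.
\end{itemize}

\subsection*{Conventions}
We work over $\bC$. Functors are derived, and categories carry their standard enhancements. We write $h^i(D)$ for $h^i(\cO(D))$. A sheaf or a divisor class is \emph{acyclic} if all its cohomology vanishes. In a semi-orthogonal sequence there are no morphisms from right to left, and $\cA^\perp=\{G\mid\RHom(\cA,G)=0\}$.

\section{Preliminaries}

\subsection{Families of categories}
Let $q\colon\cX\to B$ be a flat projective morphism of smooth quasi-projective varieties. Let $\cP\subset\Db(\cX)$ be an admissible subcategory stable under tensoring with $q^*\Perf(B)$. Its fibre at a closed point $b$, in the sense of \cite{Ku1}, is
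$$
\cP_b=\{G\in\Db(\cX_b)\mid i_{b*}G\in\cP\},
$$
where $i_b\colon\cX_b\to\cX$ is the inclusion. The morphism $q$ need not be smooth for $\cP$ to be smooth over $B$.

\begin{proposition}[{\cite[Theorem 2.10]{Ku3}}]\label{fibrewise}
If all fibres of $\cP$ are smooth and proper, then $\cP$ is smooth and proper over $B$.
\end{proposition}

Over the locus where $q$ is smooth, $\cP$ is automatically smooth and proper. So only the singular fibres of $q$ have to be examined.

\subsection{Pseudoheight}
Set $e(G,G')=\inf\{k\mid\Ext^k(G,G')\neq0\}\in\bZ\cup\{\infty\}$. Let $G_1,\dots,G_n$ be an exceptional collection on a smooth projective surface $Y$. A \emph{cycle} is a sequence
$$
G_{a_0},\ G_{a_1},\ \dots,\ G_{a_r},\ G_{a_0}\otimes\omega_Y^{-1},\qquad a_0<\dots<a_r,\quad r\geq0 .
$$
Its $r+1$ consecutive pairs are its \emph{steps}. The last is the \emph{closing} step and the others are \emph{forward} steps. The \emph{pseudoheight} of the collection is the minimum over all cycles of
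\begin{equation}\label{ph}
3+\sum_{\text{steps }(G,G')}\big(e(G,G')-1\big).
\end{equation}

\begin{proposition}[Kuznetsov \cite{Ku2}]\label{height}
Let $\cP=\langle G_1,\dots,G_n\rangle^\perp$. If the pseudoheight is positive, then $\cP\neq0$. If it is at least $4$, then the restriction map $\HH^2(Y)\to\HH^2(\cP)$ is an isomorphism.
\end{proposition}

Recall that $\HH^2(Y)=H^2(\cO_Y)\oplus H^1(T_Y)\oplus H^0(\omega_Y^{-1})$. If $K_0(Y)\cong\bZ^n$ and $\dim H^*(Y,\bC)=n$, then additivity gives $K_0(\cP)=0$ and $\HH_*(\cP)=0$. In this case $\cP$ is a phantom as soon as it is non-zero.

\section{Halphen surfaces blown up at a node}

In this section we define $X$ and compute the cohomology of the line bundles we will use. We refer to \cite[Section 2]{CD} for background on Halphen surfaces.

\subsection{The parameter space}
Let $B_n$ be the smooth irreducible variety of dimension $2n$ parametrizing ordered sequences of $n$ point blow-ups of $\bP^2$. Infinitely near points are allowed. A point $(p_1,\dots,p_9,p)$ of $B_{10}$ gives surfaces $X\to H\to\bP^2$, with $X=\mathrm{Bl}_pH$. Let $h$ be the class of a line, and let $E_1,\dots,E_9,E$ be the total exceptional classes. We regard $\mathrm{Pic}(H)$ as a sublattice of $\mathrm{Pic}(X)$, and set
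$$
f=-K_H=3h-\sum_{i=1}^9E_i,\qquad K=K_X=E-f,\qquad C=3f-2E .
$$
Thus $K^2=-1$, $C^2=-4$ and $K\cdot C=2$.

Let $\cM\subset B_{10}$ be the locus where $|C|$ contains a smooth irreducible curve, also denoted by $C$. It is rational. Its image in $H$ is an integral member of $|3f|$, singular at $p$. By Riemann--Roch $|f|$ has a member, and this is disjoint from the image of $C$. Hence $|3f|$ makes $H$ a Halphen surface of index $3$, and $p$ does not lie on the triple fibre.

Let $Z\subset B_9$ be the locus of Halphen surfaces of index $3$ whose triple fibre has smooth reduction. It is parametrized by a smooth cubic, a line bundle $\tau$ of order $3$ on it, and points $p_1,\dots,p_8$ on it. The point $p_9$ is determined by $3h-\sum p_i\sim\tau$. Monodromy is transitive on the choices of $\tau$, so $Z$ is irreducible of dimension $17$.

For very general $H\in Z$, a class in $f^\perp$ restricting trivially to the cubic is a multiple of $f$. So all fibres are irreducible, and every effective class in $f^\perp\subset\mathrm{Pic}(H)$ is a multiple of $f$.

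\begin{lemma}\label{components}
The locus $\cM$ has at most $12$ irreducible components. Each has dimension $17$ and dominates $Z$.
\end{lemma}
\begin{proof}
We have $\chi(\cO(C))=-2$ and $h^2(C)=0$. Locally on $B_{10}$, the locus $\{h^0(C)>0\}$ is therefore the locus where a map of vector bundles of ranks $n$ and $n+2$ fails to be injective. Its components have codimension at most $3$. Since $h^0(C)=1$ along $\cM$, the set $\cM$ is open in this locus. So its components have dimension at least $17$. The fibres of $\cM\to B_9$ have at most $12$ points, because $H$ has Euler number $12$.

It remains to show that Halphen surfaces of index $3$ outside $Z$ form a locus of dimension at most $16$. The triple fibre of such a surface has type ${}_3I_n$ with $n\geq1$. Contracting $E_9$ gives a weak del Pezzo surface of degree one, and maps the reduced fibre isomorphically to one of its finitely many singular anticanonical curves $F$. The point $p_9$ is a smooth point of $F$ such that $\cO_F(F-p_9)$ is $3$-torsion. This leaves finitely many choices. Hence the locus has finite fibres over $B_8$, which has dimension $16$.
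\end{proof}

Let $W=W(E_9)$ be the group generated by the reflections in the classes $E_i-E_{i+1}$, for $i\leq8$, and $h-E_1-E_2-E_3$. It fixes $f$, $E$ and $C$.

\begin{lemma}\label{weyl}
Let $X$ be very general in a component of $\cM$. If $D\in\mathrm{Pic}(X)$ is fixed by some reflection in $W$, then $h^0(wD)=h^0(D)$ for all $w\in W$.
\end{lemma}
\begin{proof}
Reordering $p_1,\dots,p_9$, and applying quadratic transformations centred at three of them, changes the morphism $X\to\bP^2$ without changing $X$. By Lemma \ref{components} these operations are defined at a general point of every component. They give a birational action of $W$ on $\cM/\mathrm{PGL}_3$. The action on components is a homomorphism $W\to\mathfrak S_{12}$.

The order of the subgroup $W(E_8)$ is divisible by $2^{14}$, while that of $\mathfrak S_{12}$ is not divisible by $2^{11}$. The proper normal subgroups of $W(E_8)$ are $1$, $\{\pm1\}$ and the even subgroup. Hence the eight simple reflections of $W(E_8)$ have the same image. The remaining simple reflection of $W$ commutes with one of these and satisfies the braid relation with another, so it has that image too.

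Thus even elements of $W$ preserve every component, which proves the claim for even $w$. By the assumption on $D$, every translate of $D$ is a translate by an even element.
\end{proof}

\subsection{A special surface}
The three main vanishing statements can be checked on a single surface with an automorphism of order $3$.

\begin{proposition}\label{special}
There is a point $X^*\in\cM$ for which $p$ is a node of its fibre, and none of the classes
$$
h-E_1+2f-3E,\qquad E_7+E_8+2f-3E,\qquad h+2f-4E
$$
is effective.
\end{proposition}
\begin{proof}
{\bf Construction.} Let $\Sigma$ be the minimal resolution of the toric cubic surface $\{xyz=w^3\}\subset\bP^3$, and let $A=-K_\Sigma$ be the hyperplane class. In the coordinates dual to $x/w$ and $y/w$, the rays of its fan pass through the nine boundary lattice points of the triangle with vertices $(2,-1)$, $(-1,2)$, $(-1,-1)$. The rays $(0,1)$, $(-1,0)$, $(1,-1)$ give a birational morphism
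$$
(xz:zw:w^2)\colon\Sigma\longrightarrow\bP^2 .
$$
We order its six blow-ups so that the pencil $(z:w)$ has class $h-E_1$.

The cubic surface is a cyclic triple cover of the plane with coordinates $(x:y:z)$. We identify the branch lines $\ell_1=\{x=0\}$, $\ell_2=\{y=0\}$, $\ell_3=\{z=0\}$ with their reduced preimages. Let $\zeta$ be a primitive cube root of unity, and set
$$
a_1=(0:1:-1),\qquad a_2=(1:0:-1),\qquad a_3=(-\zeta:1:0).
$$
These points are not collinear. Let $H^*$ be the blow-up of $\Sigma$ at $a_1,a_2,a_3$, with exceptional curves $E_7,E_8,E_9$. Then $f=A-E_7-E_8-E_9$. The only member of $|f|$ comes from $w=0$, and it is a cycle of nine $(-2)$-curves.

The cubic form
$$
\Phi=(x+\zeta y)^3+3z(x^2-xy+y^2)+3z^2(x+y)+z^3
$$
restricts to $(y+z)^3$, $(x+z)^3$ and $(x+\zeta y)^3$ on the three lines. It therefore defines a member of $|3f|$ disjoint from the cycle. The classes of its components are orthogonal to the nine curves of the cycle, so they are multiples of $f$. None equals $f$, so this member is integral.

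Near $a_3$ put $y=1$ and $u=x+\zeta$. Then $w,u$ are local coordinates on $\Sigma$, and $z=w^3/x$. Since $x^2-x+1=u(x+\zeta^2)$, we have $\Phi\equiv u^3+cuw^3$ modulo $w^6$, with $c$ a unit. In the chart $u=vw$ of $H^*$ our curve has equation $v^3+cvw$ modulo $w^3$. It has a node at the point $p=\{v=w=0\}$. We set $X^*=\mathrm{Bl}_pH^*\in\cM$.

\smallskip
{\bf Local conditions.} The valuation $\nu=\mathrm{ord}_E$ is monomial in $w,u$, with $\nu(w)=1$ and $\nu(u)=2$. Thus $\nu(z)=3$. Let $D$ be $h-E_1$ or $h$. A member of $|D+2f-mE|$ gives a section of $\cO_\Sigma(D+2A)$ with multiplicity at least $2$ at $a_1$ and $a_2$, and with $\nu\geq m+2$. These conditions are invariant under $w\mapsto\zeta w$, so it is enough to consider eigensections.

Near $a_k$ an eigensection is, up to a unit, $w^i g$, where $g$ is a form in $x,y,z$. We call $i$ its \emph{exponent} at $a_k$. At $a_1$ and $a_2$ the condition is:
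\begin{itemize}
\item for $i=0$, that $g|_{\ell_k}$ vanishes to order at least two at $a_k$;
\item for $i=1$, that $g(a_k)=0$;
\item for $i=2$, empty.
\end{itemize}
At $a_3$ the condition is $\nu(g)\geq m+2-i$. The monomials $1,u,z,u^2,uz,z^2$ have values $0,2,3,4,5,6$.

\smallskip
{\bf The first two classes.} The nef class $h-E_1+2A$ has $15$ sections by Riemann--Roch. They are the forms $zg_0+wg_1+w^2g_2$, with $g_0,g_1$ quadratic and $g_2$ linear. The exponents of the three summands are $(0,1,2)$ at $a_1$ and at $a_2$, and $(2,0,1)$ at $a_3$. Take $m=3$.
\begin{itemize}
\item The restrictions of $g_0$ to the three lines are $c_1(y+z)^2$, $c_2(x+z)^2$ and $c_3(x+\zeta y)^2$. Comparing coefficients gives $c_1=c_2=c_3$ and $c_1=\zeta^2c_3$. Hence $g_0=0$.
\item We have $\nu(g_1)\geq5$, so $g_1$ is $z$ times a linear form vanishing at $a_3$. That form also vanishes at $a_1$ and $a_2$. Hence $g_1=0$.
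\item We have $\nu(g_2)\geq4$, so $g_2=0$.
\end{itemize}
Thus the first class is not effective. The member $w=0$ of $|h-E_1|$ contains $a_1$ and $a_2$, so $h-E_1-E_7-E_8$ is effective. It follows that the second class is not effective either.

\smallskip
{\bf The third class.} The $18$ sections of $h+2A$ are the forms $xzg_0+zwg_1+w^2g_2$, with all $g_j$ quadratic. The exponents are $(2,0,1)$ at $a_1$, $(0,1,2)$ at $a_2$, and $(1,2,0)$ at $a_3$. Take $m=4$.
\begin{itemize}
\item The form $g_0$ is $z$ times a linear form vanishing at $a_3$. That form has a double zero on $\ell_2$, so it vanishes on $\ell_2$. Hence $g_0=0$.
\item The conic $g_1$ is singular at $a_3$ and meets $\ell_1$ doubly at $a_1$. So it is a multiple of the square of the line $a_1a_3$. It vanishes at $a_2$, hence $g_1=0$.
\item The form $g_2$ is a multiple of $z^2$ and vanishes at $a_1$. Hence $g_2=0$.\qedhere
\end{itemize}
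\end{proof}

\subsection{Cohomology of line bundles}
From now on $X$ is a very general point of a component of $\cM$ containing $X^*$. In particular $H$ is very general in $Z$, and $p$ is a node. We use the following letters for arbitrary $W$-translates:
\begin{itemize}
\item $\alpha$ for a translate of $E_1-E_2$;
\item $N$ for a translate of $E_1$, and $(N,N')$ for a translate of $(E_1,E_2)$;
\item $Q$ for a translate of $h-E_1$, and $\Lambda$ for a translate of $h$.
\end{itemize}
On $H$, the classes $N,N'$ are disjoint $(-1)$-curves, $Q$ defines a conic bundle, and $\Lambda$ defines a birational morphism to $\bP^2$. The class $\alpha$ is not effective.

\begin{lemma}\label{roots}
The classes $N-E$, $N+N'+f-2E$ and $\Lambda+f-3E$ are not effective.
\end{lemma}
\begin{proof}
By Lemma \ref{weyl}, if one class of a given type is effective then all are. Since $p$ cannot lie on both $E_1$ and $E_2$, the class $N-E$ is not effective. So we may view $p$ as a point of $\bP^2$. A line through $p$ contains at most one of the $p_i$, and a conic through $p$ contains at most four.

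Suppose that $N+N'+f-2E$ is effective. Then any seven of the $p_i$ lie on a cubic singular at $p$. This cubic is integral, since otherwise it would be the union of a line and a conic through $p$. Two such cubics sharing six of the $p_i$ have intersection multiplicity at least $10$, so they coincide. We obtain a singular cubic through all nine points. But the only cubic through them is smooth.

Suppose that $R=h+f-3E$ is effective. Then there is a quartic through all the $p_i$ with multiplicity at least $3$ at $p$. It consists of $4-d$ lines through $p$ and, if $d>0$, an integral curve of degree $d$ with multiplicity $d-1$ at $p$. For $d=0,1,2,3$ it contains at most $4,5,6,7$ of the $p_i$ respectively. Hence $d=4$, the quartic is smooth away from $p$, and its strict transform is an integral curve of class $R$. Put $\alpha=h-E_1-E_2-E_3$. The translate $R+\alpha$ is effective, and $R\cdot(R+\alpha)=-1$. So $\alpha$ is effective, a contradiction.
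\end{proof}

\begin{proposition}\label{coh}\mbox{ }
\begin{enumerate}
\item The classes $Q-2E$, $\ N+N'+2f-3E$ and $\Lambda+2f-4E$ have no sections.
\item The following classes are acyclic:
$$
\alpha,\quad f-E,\quad N+N'-E,\quad \Lambda-2E,\quad Q+2f-3E,
$$
$$
\pm(N-E),\quad\pm(N+N'+f-2E),\quad\pm(\Lambda+f-3E).
$$
\item The following classes have no higher cohomology:
$$
f,\quad N+f-E,\quad Q+f-2E,\quad N+N'+3f-3E,\quad \Lambda+3f-4E .
$$
Moreover $h^0(f)=1$, and each of $N+f-E$ and $\Lambda+3f-4E$ has a section that is not identically zero on $C$.
\end{enumerate}
\end{proposition}
\begin{proof}
By Proposition \ref{special}, semicontinuity and Lemma \ref{weyl}, the classes $Q+2f-3E$, $N+N'+2f-3E$ and $\Lambda+2f-4E$ are not effective. By Lemma \ref{roots} the point $p$ lies on no curve $N$. So the member of $|Q|$ through $p$ is smooth, and the morphism defined by $\Lambda$ is an isomorphism near $p$. Hence $Q-2E$, $\Lambda-2E$ and $N+N'-E$ are not effective. This proves (1).

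Every class $D$ in (2) has $\chi=0$, so it suffices to show that neither $D$ nor $K-D$ is effective. Since $f$ is nef, classes of negative degree on $f$ are not effective. For $D$, the remaining cases are covered by the previous paragraph, Lemma \ref{roots}, and the fact that $p$ is not on the triple fibre. The classes $K-D$ of non-negative degree on $f$ are
$$
E-f-\alpha,\quad 2E-2f,\quad N-f,\quad N+N'-E,\quad\Lambda-2E .
$$
The first three have non-effective push-forward to $H$, and the last two were treated above.

For (3), the normal bundle of the reduced triple fibre is non-trivial of degree zero, so $H^*(\cO(f))=\bC$. The other four line bundles are extensions of a line bundle on a smooth rational curve by an acyclic line bundle:
$$
\begin{array}{c|cccc}
\text{class}&N+f-E&Q+f-2E&N+N'+3f-3E&\Lambda+3f-4E\\ \hline
\text{sub}&f-E&f-E&N+N'-E&\Lambda-2E\\
\text{quotient}&\cO_N&\cO_{Q-E}&\cO_C&\cO_C(1)
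\end{array}
$$
Here $Q-E$ denotes the strict transform of the conic through $p$. Finally, the classes $N+f-E-C=N-2f+E$ and $\Lambda+3f-4E-C=\Lambda-2E$ are not effective. This gives the last assertion.
\end{proof}

\section{Phantoms on rational surfaces}\label{sec:rational}

Set $J=h+2f-3E$, and consider the thirteen classes
$$
D_1=h-E_8-E_9,\qquad D_2=J,\qquad D_{2+k}=E_k\quad(1\leq k\leq6),
$$
$$
D_9=J+E_7-E_8,\qquad D_{10}=J+E_7-E_9,\qquad D_{11}=E_7,
$$
$$
D_{12}=J+D_1-E,\qquad D_{13}=D_{12}+C .
$$
We put $L_i=\cO_X(D_i-D_1)$. The properties that will matter for the rational blow-down are
\begin{equation}\label{degrees}
L_i|_C\cong\cO_C\quad(i\leq11),\qquad L_{12}|_C\cong\cO_C(1),\qquad L_{13}=L_{12}(C).
\end{equation}

We call the indices $2,9,10$ \emph{high}, and the other indices $i\leq11$ \emph{low}. For $i<j$, the following table lists the classes $F=D_j-D_i$ and $F'=-F-K$ with their degrees on $K$. They govern the forward step $(L_i,L_j)$ and the closing step $(L_j,L_i\otimes\omega_X^{-1})$ respectively.
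$$
\begin{array}{c|l|lr|lr}
&(i,j)&F&K\cdot F&F'&K\cdot F'\\ \hline
1&\text{both low or both high}&\alpha&0&-\alpha+f-E&1\\
2&\text{(high, low)}&-(Q+2f-3E)&-1&Q+3f-4E&2\\
3&\text{(low, high)}&N+N'+2f-3E&1&-(N+N'+f-2E)&0\\
4&\text{(high, 12)}&N-E&0&f-N&1\\
5&\text{(low, 12)}&\Lambda+2f-4E&1&-(\Lambda+f-3E)&0\\
6&\text{(high, 13)}&N+3f-3E&2&K-(N+f-E)&-1\\
7&\text{(low, 13)}&\Lambda+5f-6E&3&K-(\Lambda+3f-4E)&-2\\
8&(12,13)&C&2&K-f&-1
\end{array}
$$
Explicitly, in row 2 the class $Q$ is $h-E_k$ for some $k$. In row 3 the pair $(N,N')$ consists of two of $E_7,E_8,E_9$, or it is $(h-E_k-E_l,E_7)$ with $k\leq6$ and $l\in\{8,9\}$. In rows 4 and 6 we have $N=h-E_k-E_l$ with $k,l\in\{7,8,9\}$. In rows 5 and 7 the class $\Lambda$ is $h$, or $2h-E_k-E_8-E_9$ with $k\leq7$.

\begin{lemma}\label{steps}
The collection $L_1,\dots,L_{13}$ is exceptional. Let $D$ be one of the classes $F,F'$ in the table.
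\begin{enumerate}
\item If $K\cdot D=0$, then $D$ is acyclic.
\item If $K\cdot D<0$, then $h^0(D)=h^1(D)=0$.
\item If $K\cdot D>0$ and $D\neq C$, then $h^0(D)=0$.
\end{enumerate}
\end{lemma}
\begin{proof}
For exceptionality we need $-F$ to be acyclic. In rows 1, 2 and 4 this is Proposition \ref{coh}(2). In rows 3 and 5 the same statement applies to the Serre dual class $K+F$. Rows 6 and 7 follow from rows 4 and 5, because $\cO(D_i-D_{12})|_C\cong\cO_C(-1)$. Row 8 holds since $X$ and $C$ are rational.

Part (1) is contained in Proposition \ref{coh}(2). Part (2) follows from Proposition \ref{coh}(3) by Serre duality; in row 2 we have $K-F=Q+f-2E$. For (3), the classes $-\alpha+f-E$ and $f-N$ have non-effective push-forward to $H$. The classes $F$ in rows 3 and 5 appear in Proposition \ref{coh}(1). The three remaining classes have negative degree on $C$. Subtracting $C$ gives $Q-2E$, $N-E$ and $\Lambda+2f-4E$, which are not effective.
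\end{proof}

The classes $D_i$ are defined on every surface parametrized by $B_{10}$.

\begin{theorem}\label{rational}
There is an open neighbourhood $U\subset B_{10}$ of $X$ over which the categories
$$
\cP_Y=\langle L_1,\dots,L_{13}\rangle^\perp\subset\Db(Y),\qquad Y\in U,
$$
form a smooth and proper family of phantoms. For general $Y\in U$ we have $\HH^2(\cP_Y)\cong H^1(Y,T_Y)\cong\bC^{12}$.
\end{theorem}
\begin{proof}
The conclusions of Lemma \ref{steps} and the acyclicity of $-K=f-E$ hold on an open neighbourhood $U$ of $X$. The $L_i$ form a relative exceptional collection on the universal surface over $U$. Its orthogonal is the required smooth and proper family.

Consider a cycle for which \eqref{ph} is finite. It has at least two steps, because $-K$ is acyclic. The degrees on $K$ of its steps are non-zero by Lemma \ref{steps}(1), and they add up to $-K^2=1$. So some step has negative degree, and for it $e\geq2$. All other steps have $e\geq1$, except possibly the single step $(L_{12},L_{13})$. The pseudoheight is therefore at least $3$. Since $K_0(Y)\cong\bZ^{13}$, Proposition \ref{height} shows that $\cP_Y$ is a phantom.

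For general $Y$ the class $C$ is not effective, since near $X$ its effective locus is $\cM$, of dimension $17$. The pseudoheight is then at least $4$. Hence $\HH^2(\cP_Y)\cong\HH^2(Y)=H^1(Y,T_Y)$, which has dimension $20-8=12$.
\end{proof}

\section{Phantoms on Dolgachev surfaces}\label{sec:smoothing}

\subsection{The degeneration}
Let $X\to S_0$ be the contraction of $C$. The surface $S_0$ is projective, with one singular point of type $\frac14(1,1)$.

\begin{lemma}\label{unobs}
We have $H^2(S_0,T_{S_0})=0$.
\end{lemma}
\begin{proof}
By duality we must show that $\Omega^1_X(E-f)$ has no sections on $X\setminus C$. Such a section is a rational $1$-form, regular outside the fibre $C+2E$, with at most a simple pole along $E$. The elliptic fibration has a nodal fibre, so it is not isotrivial. Hence the restriction of $\Omega^1_X$ to a general fibre is a non-split extension of $\cO$ by $\cO$, and its only sections are conormal. So the form is $g(t)\,dt$, where $t$ is a coordinate on the base with $C+2E$ lying over $\infty$. Regularity along the other fibres forces $g$ to be a polynomial. If $g\neq0$, the form has a pole of order at least $3$ along $E$. Hence $g=0$.
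\end{proof}

The singular point has the $\mathbb Q$-Gorenstein smoothing $xy-z^2\colon\mathbb A^3/\{\pm1\}\to\mathbb A^1$. By Lemma \ref{unobs} there are no local-to-global obstructions to deforming $S_0$; see \cite{Wa} and \cite[Section 2]{LP}. Ample line bundles lift because $H^2(\cO_{S_0})=0$. By Artin approximation we obtain a flat projective family $\cS\to B$ over a smooth connected affine pointed curve $(B,0)$, with central fibre $S_0$, inducing this local smoothing. We will freely replace $B$ by an affine \'etale neighbourhood of $0$.

Let $q\colon\cX\to B$ be the blow-up of the singular point of $\cS$. The threefold $\cX$ is smooth, and so are the fibres over $B\setminus\{0\}$. The central fibre is the reduced normal crossings divisor
$$
\cX_0=X\cup_C\Pi,\qquad\Pi\cong\bP^2,
$$
where $C\subset\Pi$ is a smooth conic. The normal bundles of the components are $\cO_X(-C)$ and $\cO_\Pi(-2)$. We have exact sequences
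\begin{gather}
0\to\cO_\Pi(-2)\to\cO_{\cX_0}\to\cO_X\to0,\label{seqX}\\
0\to\cO_X(-C)\to\cO_{\cX_0}\to\cO_\Pi\to0.\label{seqP}
\end{gather}
If $D\cdot C=0$, we denote by $\cO_{\cX_0}(D)$ the line bundle obtained by gluing $\cO_X(D)$ to $\cO_\Pi$. By \eqref{seqX},
\begin{equation}\label{same}
H^*(\cX_0,\cO_{\cX_0}(D))=H^*(X,\cO_X(D)).
\end{equation}
Set $\cF=\omega_{\cX/B}^{\otimes2}(-\Pi)$. Since $2K+C=f$, adjunction gives $\cF|_{\cX_0}\cong\cO_{\cX_0}(f)$.

The next statement is well known, and we include a short proof.

\begin{lemma}\label{isdolg}
For $b\neq0$ near $0$, the fibre $S=\cX_b$ is a Dolgachev surface of type $(2,3)$. It satisfies $K_0(S)\cong\bZ^{12}$ and $h^1(T_S)=10$.
\end{lemma}
\begin{proof}
By \eqref{same}, $S$ has $p_g=q=0$, and $H^*(\cX_0,\cF|_{\cX_0})=\bC$. So the reduced triple fibre of $X$ deforms to the unique member of $|2K_S|$, a smooth connected curve of self-intersection zero. Thus $S$ is a minimal elliptic surface over $\bP^1$ of Kodaira dimension one.

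By the canonical bundle formula, $P_2(S)=1$ means that there are exactly two multiple fibres. If their multiplicities are $a$ and $a'$, then
$$
P_n(S)=\max\big(0,\ 1+n-\lceil n/a\rceil-\lceil n/a'\rceil\big).
$$
Semicontinuity gives $P_4\leq h^0(X,2f)=1$ and $P_6\leq h^0(X,3f)=2$. The first inequality forces $a,a'\leq3$, and the second excludes $(3,3)$. The pair $(2,2)$ has Kodaira dimension zero, so the type is $(2,3)$.

Such a surface is simply connected \cite{Do}, so $\mathrm{Pic}(S)\cong\bZ^{10}$. Also $\mathrm{CH}_0(S)\cong\bZ$ by \cite{BKL}. Hence $K_0(S)\cong\bZ^{12}$.

The sheaf $T_{\cS/B}$ is flat over $B$, and its restriction to $S_0$ maps isomorphically to $T_{S_0}$ away from one point. So $h^2(T_S)=0$ by Lemma \ref{unobs} and semicontinuity. A non-ruled surface with non-zero Euler number has no vector fields. Riemann--Roch now gives $h^1(T_S)=10$.
\end{proof}

\subsection{The exceptional collection}
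For $i\leq11$ set $\cL_{i,0}=\cO_{\cX_0}(D_i-D_1)$. The last two line bundles are replaced by a single bundle of rank two. The restriction of $T_\Pi(-1)$ to the conic $C\cong\bP^1$ is $\cO_C(1)^{\oplus2}$. Following Hacking \cite{Ha}, we let $\cV_0$ be the bundle on $\cX_0$ obtained by gluing $L_{12}^{\oplus2}$ to $T_\Pi(-1)$.

\begin{lemma}\label{hacking}
The collection $\cL_{1,0},\dots,\cL_{11,0},\cV_0$ is exceptional. Moreover, for $i\leq11$:
\begin{enumerate}
\item $\mathrm{Hom}(\cL_{i,0},\cV_0)=0$;
\item $\Ext^{>0}(\cL_{i,0},\cV_0(f))=0$ and $\Ext^{>0}(\cV_0,\cV_0(f))=0$.
\end{enumerate}
\end{lemma}
\begin{proof}
The line bundles form an exceptional collection by \eqref{same} and Lemma \ref{steps}. Tensor \eqref{seqX} with $\cV_0^\vee\otimes\cL_{i,0}$. The outer terms are $\Omega^1_\Pi(-1)$ and $(L_{12}^{-1}\otimes L_i)^{\oplus2}$, and both are acyclic. So $\RHom(\cV_0,\cL_{i,0})=0$.

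The classes $-C$ and $f-C$ are acyclic on $X$, because the unique sections of $\cO_X$ and $\cO_X(f)$ vanish nowhere on $C$. Hence \eqref{seqP} identifies both $\RHom(\cV_0,\cV_0)$ and $\RHom(\cV_0,\cV_0(f))$ with $\RHom(T_\Pi,T_\Pi)=\bC$.

For $\epsilon\in\{0,1\}$, sequence \eqref{seqX} gives
$$
0\to T_\Pi(-3)\to\cL_{i,0}^{-1}\otimes\cV_0(\epsilon f)\to\cO_X(D_{12}-D_i+\epsilon f)^{\oplus2}\to0 .
$$
The only cohomology of $T_\Pi(-3)\cong\Omega^1_\Pi$ is $H^1=\bC$. For $\epsilon=0$ the right-hand term has no sections, by rows 4 and 5 of the table. This proves (1).

For $\epsilon=1$ the class on the right is $N+f-E$ or $\Lambda+3f-4E$. By Proposition \ref{coh}(3), it remains to show that the connecting map to $H^1(T_\Pi(-3))$ is non-zero. It factors through restriction to $C$ and the surjection
$$
H^0(C,T_\Pi(-1)|_C)=H^0(\cO_C(1))\otimes\bC^2\longrightarrow H^1(T_\Pi(-3))=\bC .
$$
This surjection is equivariant for the action of $\mathrm{SL}_2$ on $(\Pi,C)$, and $H^0(\cO_C(1))$ is irreducible. So it is non-zero on $s\otimes\bC^2$ for every $s\neq0$. The last assertion of Proposition \ref{coh}(3) provides such an $s$.
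\end{proof}

Exceptional bundles are unobstructed. After an \'etale base change, our bundles therefore extend to bundles $\cL_1,\dots,\cL_{11},\cV$ on $\cX$. Shrinking $B$, we may assume that they form an exceptional collection on every fibre.

\begin{theorem}\label{dolgachev}
For $b\neq0$ near $0$ and $S=\cX_b$, the category
$$
\cP_S=\langle\cL_1|_S,\dots,\cL_{11}|_S,\cV|_S\rangle^\perp\subset\Db(S)
$$
is a phantom, and $\HH^2(\cP_S)\cong H^1(S,T_S)\cong\bC^{10}$.
\end{theorem}
\begin{proof}
By Lemma \ref{isdolg} and Proposition \ref{height} it suffices to show that the pseudoheight is at least $4$. Write $G_1,\dots,G_{12}$ for the collection. Assign level $0$ to the low line bundles, level $1$ to the high ones, and level $2$ to $\cV|_S$. Twisting by $\omega_S^{-1}$ does not change the level. We claim that:
\begin{enumerate}
\item[(a)] a step between different indices of the same level has $e=\infty$;
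\item[(b)] a step that raises the level has $e\geq1$;
\item[(c)] a step that lowers the level has $e\geq2$, and so does each step $(G_i,G_i\otimes\omega_S^{-1})$.
\end{enumerate}
For forward steps this follows by semicontinuity from \eqref{same}, Lemma \ref{steps} for rows 1--3, and Lemma \ref{hacking}(1).

For closing steps, Serre duality gives
$$
\Ext^k(G_j,G_i\otimes\omega_S^{-1})\cong\Ext^{2-k}(G_i,G_j\otimes\cF|_S)^\vee,\qquad i\leq j,
$$
and we apply semicontinuity to the right-hand side. The case $j=12$ is Lemma \ref{hacking}(2). For $j\leq11$ we need the cohomology of $D_j-D_i+f$ on $X$.
\begin{itemize}
\item If $i=j$, the class is $f$, which has no higher cohomology.
\item In row 1 it is $\alpha+f$. It has $\chi=0$, and neither it nor its Serre dual has effective push-forward to $H$. So it is acyclic.
\item In row 2 it is $K-(Q-2E)$, which has $h^2=0$.
\item In row 3 it is $N+N'+3f-3E$, which has no higher cohomology.
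\end{itemize}
This proves the claim.

A cycle for which \eqref{ph} is finite has no step of type (a). It returns to its initial level, so it has a step of type (c). Hence \eqref{ph} is at least $4$.
\end{proof}

\section{The family of phantoms}\label{sec:family}

We now show that the categories $\cP_S$ extend across $0\in B$, with limit $\cP_X$. Consider the sequence of objects of $\Db(\cX)$
\begin{equation}\label{total}
\cL_1,\ \dots,\ \cL_{11},\ \cO_\Pi,\ L_{12}(-C),\ \cV .
\end{equation}
The two sheaves $\cO_\Pi$ and $L_{12}(-C)$ are extended by zero from $\Pi$ and from $X$. Let $\cA$ be the thick subcategory generated by \eqref{total}, and set $\cP=\cA^\perp$. Since $B$ is affine, both are stable under tensoring with $q^*\Perf(B)$. Duality for the two divisors gives, for $G\in\Db(\cX)$,
\begin{equation}\label{dual}
\begin{aligned}
\RHom_{\cX}(\cO_\Pi,G)&\cong\RHom_\Pi(\cO_\Pi(2),G|_\Pi)[-1],\\
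\RHom_{\cX}(L_{12}(-C),G)&\cong\RHom_X(L_{12},G|_X)[-1].
\end{aligned}
\end{equation}

\begin{lemma}\label{adm}
The subcategory $\cP$ is admissible.
\end{lemma}
\begin{proof}
The two torsion sheaves in \eqref{total} are exceptional, because the normal bundles of $\Pi$ and $X$ are acyclic. They have proper support, so each generates an admissible subcategory. Each of the twelve bundles is relatively exceptional, so it generates an admissible subcategory equivalent to $\Db(B)$.

We check that \eqref{total} is semi-orthogonal. Between the bundles this holds on every fibre, hence on $\cX$. By \eqref{dual}, both torsion sheaves have vanishing $\RHom$ to each $\cL_i$, and
$$
\RHom(L_{12}(-C),\cO_\Pi)=H^*(\cO_C(-1))[-1]=0 .
$$
Finally, $\RHom(\cV,\cO_\Pi)=H^*(\Omega^1_\Pi(1))=0$ and $\RHom(\cV,L_{12}(-C))=H^*(\cO_X(-C))^{\oplus2}=0$.

It follows that $\cA$ is admissible, so $\cP$ is left admissible. By relative duality $\cP$ is also the left orthogonal of the admissible subcategory $\cA\otimes\omega_{\cX/B}$. Hence it is right admissible too.
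\end{proof}

Let $\cQ\subset\Perf(\cX_0)$ be the full subcategory of objects $G$ with $G|_X\in\cP_X$ and $G|_\Pi\in\langle\cO_\Pi\rangle$.

\begin{lemma}\label{glue}\mbox{ }
\begin{enumerate}
\item Restriction to $X$ is an equivalence $\cQ\simeq\cP_X$.
\item A perfect complex $G$ on $\cX_0$ lies in $\cQ$ if and only if the complexes
$$
\RHom_\Pi(\cO_\Pi(2),G|_\Pi),\quad\RHom_X(L_{12},G|_X),\quad\RHom(\cV_0,G),\quad\RHom(\cL_{i,0},G)
$$
vanish, for all $i\leq11$.
\end{enumerate}
\end{lemma}
\begin{proof}
By \eqref{degrees} there is an exact sequence
\begin{equation}\label{pair}
0\to L_{13}^{-1}\to L_{12}^{-1}\to\cO_C(-1)\to0 .
\end{equation}
If $G\in\cP_X$, it gives $H^*(C,G|_C(-1))=0$, that is, $G|_C\in\langle\cO_C\rangle$. Perfect complexes glue along closed immersions \cite[Section 16.2]{Lu}, so
$$
\Perf(\cX_0)\simeq\Perf(X)\times_{\Perf(C)}\Perf(\Pi).
$$
Thus $\cQ\simeq\cP_X\times_{\langle\cO_C\rangle}\langle\cO_\Pi\rangle$. Restriction $\langle\cO_\Pi\rangle\to\langle\cO_C\rangle$ is an equivalence, which proves (1).

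For (2), the first two complexes vanish for all objects of $\cQ$, so we may assume that they vanish for $G$. Then \eqref{seqX} gives
$$
\RHom(\cV_0,G)\cong\RHom_\Pi(T_\Pi(1),G|_\Pi),\qquad\RHom(\cL_{i,0},G)\cong\RHom_X(L_i,G|_X).
$$
By the Euler sequence, $\cO_\Pi(2)$ and $T_\Pi(1)$ generate $\langle\cO_\Pi(1),\cO_\Pi(2)\rangle$. Hence $\RHom(\cV_0,G)=0$ if and only if $G|_\Pi\in\langle\cO_\Pi\rangle$. In that case $G|_C\in\langle\cO_C\rangle$, and \eqref{pair} gives $\RHom_X(L_{13},G|_X)=0$. The remaining conditions then say exactly that $G|_X\in\cP_X$.
\end{proof}

\begin{theorem}\label{main}
After shrinking $B$, the category $\cP$ is smooth and proper over $B$. Its fibre at $0$ is equivalent to the phantom $\cP_X$ on the rational surface $X$. Its fibre at $b\neq0$ is the phantom $\cP_S$ on the Dolgachev surface $S=\cX_b$.
\end{theorem}
\begin{proof}
For $b\neq0$ the two torsion sheaves impose no condition on $i_{b*}G$. So $\cP_b=\cP_S$ by adjunction, and Theorem \ref{dolgachev} applies.

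Write $i=i_0$. We first show that
$$
i^*\cP\subset\cQ\subset\cP_0 .
$$
Let $P\in\cP$. Then $i^*P$ satisfies the first two conditions of Lemma \ref{glue}(2) by \eqref{dual}, and the others by base change. This is the first inclusion. Now let $G\in\cQ$. By adjunction $i_*G$ is right orthogonal to $\cV$ and to the $\cL_j$. The complex $i^*i_*G$ is an extension of $G$ by $G[1]$, so it lies in $\cQ$. By \eqref{dual}, $i_*G$ is also right orthogonal to the two torsion sheaves. This is the second inclusion.

Next we show that $\cQ=\cP_0$. Let $G\in\cP_0$. The functor $\RHom(-,G)$ takes perfect values on $\cQ$, because $\cQ$ consists of perfect complexes on a projective scheme. The category $\cQ\simeq\cP_X$ is smooth and proper, so this functor is represented by an object $G'\in\cQ$. The cone $G''$ of the resulting map $G'\to G$ lies in $\cP_0\cap\cQ^\perp$. For every $P\in\cP$ we get
$$
\RHom(P,i_*G'')=\RHom(i^*P,G'')=0 .
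$$
Taking $P=i_*G''$ shows that $G''=0$. Hence $\cP_0=\cQ\simeq\cP_X$.

Thus every fibre of $\cP$ is smooth and proper. By Lemma \ref{adm} and Proposition \ref{fibrewise}, $\cP$ is smooth and proper over $B$.
\end{proof}

\end{document}
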